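# The Streaming Complexity of Estimating Maximum Matching Size

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every $p$-pass streaming algorithm that $\alpha$-approximates the maximum matching size of an $n$-vertex graph in an insertion-only stream needs $\Omega(n/(p\alpha^2\log n))$ bits, for all $\alpha$ up to $c\sqrt n/\log n$. This matches the one-pass $\tilde O(n/\alpha^2)$ algorithm of Assadi, Khanna and Li. It determines the space–approximation tradeoff up to logarithmic factors, even with polylogarithmically many passes. Previously, a one-pass constant-factor approximation in polylogarithmic space had not been ruled out.

For dynamic streams, we prove that every one-pass $n^{o(1)}$-approximation needs $n^{2-o(1)}$ bits. Finally, we show that a polylogarithmic loss in the insertion-only bound is unavoidable: one pass and $n/(\log n)^{\Omega(1)}$ bits suffice for a $(2+\varepsilon)$-approximation.

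## 1. Introduction

Let $\mu(G)$ be the maximum matching size of a simple graph $G$ on $n$ vertices. An *$\alpha$-approximation* outputs a number in $[\mu/\alpha,\mu]$ with probability at least $2/3$.

Space is the number of bits kept between stream updates. Algorithms may perform arbitrary computation and have free read-only access to a random string. Logarithms are base 2, and $n$ is sufficiently large.

### Previous results

The greedy algorithm gives a 2-approximation in $O(n)$ bits. Assadi, Khanna and Li [AKL17] gave one-pass $\alpha$-approximations, for $2\le\alpha\le\sqrt n$, using $\tilde O(n/\alpha^2)$ space in insertion-only streams and $\tilde O(n^2/\alpha^4)$ space in dynamic streams, which also allow deletions. They asked for the true tradeoff. Kapralov, Khanna and Sudan [KKS14] had earlier asked for lower bounds against polylogarithmic approximation.

The known randomized lower bounds for insertion-only streams concern ratios below 2:

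- $\Omega(\sqrt n)$ for ratios below $3/2$, from Boolean Hidden Matching [EHLMO15].
- $n^{\Omega(1/\log\log n)}$ for ratios below $e/(e-1)$; see [AKL17].
- $n^{1-O(\varepsilon)}$ for ratio $1+\varepsilon$ [BS15], strengthened in [AKL17]. Noisy Boolean Hidden Hypermatching gives refinements for graphs with small components [KMTWZ22].
- Multi-pass bounds for ratio $1+\varepsilon$ [AKSY20, AN21].

Lower bounds for arbitrary constant ratios were known for deterministic algorithms [CK16] and against white-box adversaries [EKSZ26]. The recent optimality of greedy [AJX26] concerns outputting a matching. To our knowledge, nothing excluded a randomized 10-approximation of $\mu$ in one pass and polylogarithmic space. When edges arrive in random order, a constant approximation in $O(\log^2 n)$ bits does exist [FHM26], following [KKS14, KMNT20].

For dynamic streams, the best lower bound for large $\alpha$ was $\Omega(n/\alpha^2)$. A nearly quadratic bound was known only for ratios close to 1 [AKL17].

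### New results

**Theorem 1.** There is an absolute constant $c>0$ such that, for $1\le\alpha\le c\sqrt n/\log n$, every $p$-pass $\alpha$-approximation of $\mu$ in insertion-only streams uses

$$\Omega\!\left(\frac{n}{p\,\alpha^2\log n}\right)$$

bits. This holds even for bipartite graphs in which the vertices of one side arrive in random order, each with all its edges. The same bound holds for estimating the minimum vertex cover size, and for estimating the rank, over any field, of a $0/1$ matrix presented row by row.

Thus the insertion-only space complexity is $\tilde\Theta(n/\alpha^2)$. With polylogarithmic space and passes, the best achievable ratio is $\tilde\Theta(\sqrt n)$.

**Theorem 2.** For every $\alpha\ge1$, every one-pass $\alpha$-approximation of $\mu$ in dynamic streams uses $\Omega\big(n^2/(\alpha^{24}\log^{28}n)\big)-O(1)$ bits. This holds even if the graph is simple and bipartite at all times and all insertions precede all deletions.

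Thus, for polylogarithmic $\alpha$, storing the whole graph is optimal up to polylogarithmic factors. We have not optimized the exponents.

**Theorem 3.** For every fixed $\varepsilon>0$, there is a one-pass $(2+\varepsilon)$-approximation of $\mu$ for general graphs in insertion-only streams that uses $O(n/(\log n)^{1/17})$ bits.

By Theorems 1 and 3, the one-pass insertion-only complexity is $n/(\log n)^{\Theta(1)}$ bits for every constant $\alpha>2$.

### The main idea

Call the two sides of a bipartite graph *rows* and *columns*. We hide a small set of hub columns. Each arriving row is joined to a random subset of the hubs and possibly to some non-hub columns. If many rows have a non-hub neighbor, there is a large matching. If few do, there is a small vertex cover.

Deciding whether one row has a non-hub neighbor is a set disjointness problem. A hybrid argument over the rows, however, leaves an advantage of only about $1/n$, which is normally achievable with very little communication.

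We overcome this by choosing two distributions for the number of non-hub neighbors that agree in their first $\Theta(\log n)$ moments. We then prove that the acceptance probability of any short protocol is extremely close to a low-degree polynomial in the intersection density (Theorem 5). This is the main new tool.

Moment matching comes from the theory of support-size estimation [RRSS09, WY19]. Hybrid arguments for graph streams appear in [KKS15]. Razborov [Raz03] approximated acceptance probabilities by polynomials in the intersection size. His method also applies to quantum protocols, so it cannot give the nearly linear bound needed here.

## 2. Two distributions with matching moments

**Lemma 4.** Let $k\ge1$ be an integer, let $0<\varepsilon\le1$, and put $\Lambda=1+4k^2/\varepsilon$. There are random variables $\lambda_Y,\lambda_N\in[0,\Lambda]$ such that

$$\mathbb E\lambda_Y^j=\mathbb E\lambda_N^j\quad(0\le j\le k),\qquad \Pr[\lambda_Y=1]\ge1-\tfrac\varepsilon2,\qquad \Pr[\lambda_N=0]\ge1-\tfrac\varepsilon2 .$$

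*Proof.* Let $Q$ be the degree-$k$ Chebyshev polynomial, moved affinely from $[-1,1]$ to $[1,\Lambda]$. It takes alternating values $\pm1$ at points $1=t_0<\dots<t_k=\Lambda$. By Lagrange interpolation, every polynomial $P$ of degree at most $k$ satisfies

$$P(0)=\sum_i c_iP(t_i),\qquad c_i=\prod_{j\ne i}\frac{t_j}{t_j-t_i}.$$

Here $c_i$ has sign $(-1)^i$, $c_0\ge1$, and $\sum_i c_i=1$. Taking $P=Q$ and using $\operatorname{arccosh}(1+z)\le\sqrt{2z}$ gives

$$\sum_i|c_i|=|Q(0)|=\cosh\!\Big(k\operatorname{arccosh}\big(1+\tfrac2{\Lambda-1}\big)\Big)\le\cosh\sqrt\varepsilon\le1+\varepsilon .$$

Hence $\beta=\sum_{i\text{ odd}}|c_i|\le\varepsilon/2$.

Let $\lambda_Y=t_i$ with probability $c_i/(1+\beta)$ for even $i$. Let $\lambda_N=0$ with probability $1/(1+\beta)$, and $\lambda_N=t_i$ with probability $|c_i|/(1+\beta)$ for odd $i$. The interpolation identity says that the moments agree. ∎

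We also use the following consequence of concavity. If $\pi_1,\dots,\pi_K\ge0$ have sum at most 1 and $\eta>0$, then

$$\sum_i\pi_i^{1/(1+\eta)}\le K^{\eta}.\tag{1}$$

## 3. A coefficient bound for disjointness protocols

For $0\le\theta\le1/4$, define a distribution on $\{0,1\}^2$ by

$$\nu_\theta(0,0)=\tfrac12+\theta,\qquad \nu_\theta(0,1)=\nu_\theta(1,0)=\tfrac14-\theta,\qquad \nu_\theta(1,1)=\theta .$$

Both marginals are Bernoulli$(1/4)$ for every $\theta$. The distribution $\nu_0$ is the mixture of product distributions used for disjointness in [BJKS04].

For a polynomial $F(\theta)=\sum_jF_j\theta^j$, write $[F]_r=\sum_j|F_j|r^j$.

**Theorem 5.** Consider a randomized two-party protocol on $\{0,1\}^m\times\{0,1\}^m$ with any number of rounds and at most $C$ bits of communication, including the output bit. Let $F(\theta)$ be its acceptance probability under $\nu_\theta^{\otimes m}$. Then

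$$[F]_r\le 2^{2200\,rC}\qquad\text{for all }0<r\le1/2200 .$$

Fix $r$, and set $\eta=2200r\le1$ and $\kappa=16r<1/2$. All function norms in this section are $L_{1+\eta}$ norms.

For real functions $f_0,f_1$ on a probability space, put

$$\bar f=\frac{f_0+f_1}2,\qquad f'=\frac{f_1-f_0}2,\qquad N(f)=\left(\frac{\|f_0\|^{1+\eta}+\|f_1\|^{1+\eta}}2\right)^{1/(1+\eta)}.$$

We use the sharp uniform convexity inequality for $L_{1+\eta}$ [BCL94]:

$$N(f)^2\ge\|\bar f\|^2+\eta\|f'\|^2.\tag{2}$$

**Lemma 6.** For any two such pairs $(f_0,f_1)$ and $(g_0,g_1)$, possibly on different spaces,

$$\begin{aligned}
&\tfrac12\|\bar f\|\|g_0\|+\tfrac12\|f_0\|\|\bar g\|+4r\|f'\|\|g'\|\\
&\qquad\le(\tfrac12-\kappa)\big(N(f)\|g_0\|+\|f_0\|N(g)\big)+\kappa\big(N(f)N(g)+\|f_0\|\|g_0\|\big).
\end{aligned}$$

*Proof.* The claim is trivial if $N(f)N(g)=0$. Otherwise normalize so that $N(f)=N(g)=1$. Write

$$a=\|f_0\|,\qquad b=\|g_0\|,\qquad u=\|f'\|,\qquad v=\|g'\|.$$

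The triangle inequality gives $u,v\le1$. The number $N(f)=1$ lies between $\|f_0\|$ and $\|f_1\|$, which differ by at most $2u$. So $|1-a|\le2u$, and likewise $|1-b|\le2v$.

By (2), $\|\bar f\|\le1-\eta u^2/2$ and $\|\bar g\|\le1-\eta v^2/2$. The right side of the lemma equals $\frac12(a+b)+\kappa(1-a)(1-b)$. It therefore suffices to prove

$$4r\,uv\le\tfrac\eta4(u^2b+v^2a)+\kappa(1-a)(1-b).\tag{3}$$

If $a,b\le1/2$, the last term is at least $\kappa/4=4r$, and (3) holds.

In every other case, $u^2b+v^2a\ge uv/8$:

- If $a,b\ge1/2$, this follows from $u^2+v^2\ge2uv$.
- If $a\le1/2\le b$, then $u\ge1/4\ge v/4$, so $u^2b\ge uv/8$. The remaining case is symmetric.

The right side of (3) is then at least $(\eta/32-4\kappa)uv\ge4r\,uv$. ∎

*Proof of Theorem 5.* For real functions $f,g$ on $\{0,1\}^m$, define the following polynomial in $\theta$:

$$P_m(f,g)=\sum_{x,y}\nu_\theta^{\otimes m}(x,y)f(x)g(y).$$

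For $U\subseteq[m]$, let $\|f\|_U$ be the norm of $f$ under the uniform distribution on strings supported in $U$.

Choose random sets $U,V\subseteq[m]$ as follows. Independently, each coordinate lies in $U$ only, in $V$ only, in both, or in neither, with respective probabilities $\frac12-\kappa,\ \frac12-\kappa,\ \kappa,\ \kappa$. We claim that

$$[P_m(f,g)]_r\le\mathbb E_{U,V}\,\|f\|_U\|g\|_V.\tag{4}$$

For $m=0$ this is an equality. For the induction step, let $f_0,f_1,g_0,g_1$ be the restrictions obtained by fixing the last coordinate. The definition of $\nu_\theta$ gives

$$P_m(f,g)=\tfrac12P_{m-1}(\bar f,g_0)+\tfrac12P_{m-1}(f_0,\bar g)+4\theta\,P_{m-1}(f',g').$$

By induction, with random sets $U',V'\subseteq[m-1]$,

$$[P_m(f,g)]_r\le\mathbb E\Big[\tfrac12\|\bar f\|_{U'}\|g_0\|_{V'}+\tfrac12\|f_0\|_{U'}\|\bar g\|_{V'}+4r\|f'\|_{U'}\|g'\|_{V'}\Big].$$

Apply Lemma 6 for each fixed $U',V'$. For these norms, $N(f)=\|f\|_{U'\cup\{m\}}$ and $\|f_0\|_{U'}=\|f\|_{U'}$, and similarly for $g$. The right side of Lemma 6 is thus exactly the average over the four placements of coordinate $m$. This proves (4).

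A deterministic protocol accepts on a disjoint union of at most $2^C$ rectangles $X_i\times Y_i$, so $F=\sum_iP_m(1_{X_i},1_{Y_i})$. Let $\pi_{U,V}$ be the product of the uniform distributions on strings supported in $U$ and in $V$. By (4) and (1),

$$[F]_r\le\mathbb E_{U,V}\sum_i\pi_{U,V}(X_i\times Y_i)^{1/(1+\eta)}\le2^{\eta C}.$$

A randomized protocol is an average of deterministic ones, and $[\cdot]_r$ is convex. ∎

## 4. Insertion-only streams: proof of Theorem 1

Set

$$T=\lfloor n/10\rfloor,\quad \varepsilon=\frac1{100\alpha},\quad m=\lfloor\varepsilon T\rfloor,\quad w=\lceil8T/m\rceil,\quad k=\lceil2\log(4T)\rceil,$$

and take $\Lambda,\lambda_Y,\lambda_N$ from Lemma 4. Since $\Lambda/m=O(\alpha^2\log^2n/n)$, a sufficiently small constant $c$ ensures $\Lambda/m\le1/4400$.

### The hard distributions

There are $T$ rows, and the column set is $[m]\times[w]$. This uses at most $10T\le n$ vertices. The remaining vertices are isolated.

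Choose $x\in\{0,1\}^m$ with independent Bernoulli$(1/4)$ coordinates, and choose $h\in[w]^m$ uniformly. The *hubs* are the columns $(i,h_i)$ with $x_i=0$.

Given $x$ and $h$, generate the rows independently. A row with parameter $\lambda$ samples $y$ from $\nu_{\lambda/m}^{\otimes m}$ conditioned on the first string being $x$. For each $i$ with $y_i=1$, the row is joined to

- the hub $(i,h_i)$, if $x_i=0$;
- an independent uniform column of $\{i\}\times[w]$, if $x_i=1$.

In the YES distribution, the row parameters are independent copies of $\lambda_Y$. In the NO distribution, they are independent copies of $\lambda_N$. The stream presents the rows one at a time. The rows are exchangeable, so the proof also covers random row order.

**NO graphs have a small vertex cover.** A row with parameter 0 is adjacent only to hubs. The expected number of other rows is at most $\varepsilon T/2$. By Markov's inequality, with probability at least $0.95$ these rows and the hubs form a vertex cover of size at most $11\varepsilon T$.

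**YES graphs have a large induced matching.** With probability $1-o(1)$, we have $|x|=(1/4+o(1))m$. Fix such an $x$, and let $W=\{i:x_i=1\}\times[w]$. Then $|W|\ge T$. A row with parameter 1 has exactly one neighbor in $W$ with probability

$$|x|\,\frac4m\Big(1-\frac4m\Big)^{|x|-1}=e^{-1}+o(1).$$

So each row independently has exactly one neighbor in $W$ with probability at least $1/3$, and that neighbor is uniform in $W$. Until $T/8$ distinct columns have occurred in this way, each row supplies a new one with probability at least $7/24$.

By a Chernoff bound, at least $T/8$ distinct columns occur with probability $1-o(1)$. Choosing one such row for each of them gives an induced matching.

An induced matching is an identity submatrix of the biadjacency matrix. The rank of that matrix over any field is at most the vertex cover size. Hence matching size, vertex cover size and rank are all at least $T/8$ in the YES case and at most $11\varepsilon T$ in the NO case, with the stated probabilities.

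Since $T/(8\alpha)>11\varepsilon T$, thresholding an $\alpha$-approximation gives a test whose acceptance probabilities on YES and NO differ by at least $1/4$.

### Reduction to two players

Suppose the test uses $p$ passes and $s$ bits. In hybrid $t$, the first $t$ rows use $\lambda_Y$ and the others use $\lambda_N$. For some $t$, the acceptance probabilities on hybrids $t-1$ and $t$ differ by at least $1/(4T)$.

Consider the following protocol on inputs $x$ for Alice and $y$ for Bob.

1. The players sample $h$ publicly.
2. Alice uses $x$ and $h$ to generate every row other than $t$. She uses $\lambda_Y$ before row $t$ and $\lambda_N$ after it.
3. Bob gives row $t$ the neighborhood $\{(i,h_i):y_i=1\}$.
4. In each pass, the memory state goes from Alice to Bob and back. Alice announces the final answer.

The communication is $C\le2ps+1$.

Alice's rows never use the values $h_i$ with $x_i=1$. These values therefore serve as the independent uniform choices for row $t$. Consequently, if $(x,y)\sim\nu_{\lambda/m}^{\otimes m}$, the stream has exactly the hybrid distribution with the parameter of row $t$ fixed to $\lambda$. This also uses that the marginal of $x$ does not depend on $\lambda$.

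Let $F$ be the protocol's acceptance polynomial. Lemma 4 cancels its terms of degree at most $k$, and Theorem 5 bounds the rest:

$$\frac1{4T}\le\big|\mathbb EF(\lambda_Y/m)-\mathbb EF(\lambda_N/m)\big|\le\sum_{j>k}|F_j|\Big(\frac\Lambda m\Big)^j\le2^{-k}[F]_{2\Lambda/m}\le2^{-k+4400\Lambda C/m}.$$

Since $\log(4T)\le k/2$, we conclude that

$$2ps+1\ge\frac{km}{8800\Lambda}=\Omega\Big(\frac{\varepsilon^2T}{k}\Big)=\Omega\Big(\frac n{\alpha^2\log n}\Big).\qquad∎$$

## 5. Dynamic streams: proof of Theorem 2

We again change one row at a time and match moments. Theorem 5 is replaced by the hypercontractive calculation behind Boolean Hidden Matching [GKKRW07, VY11]. As in [DK20], the stream inserts a dense random graph and then deletes most of it.

We may assume that $n$ exceeds a large constant times $\alpha^{12}\log^{14}n$, since otherwise the claim is trivial. Apply Lemma 4 with $\varepsilon=1/(100\alpha)$ and $k=\lceil\log(16n)\rceil$. Let $D=\lceil\Lambda\rceil$, choose a prime $q\in[D/\varepsilon,4D/\varepsilon]$, and set

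$$M=\Big\lceil\frac{2Dq^2}\varepsilon\Big\rceil,\quad g=\Big\lfloor\frac n{4DMq^2}\Big\rfloor,\quad T=gq^2,\quad m=\lfloor\varepsilon T\rfloor,\quad r=\lfloor m/D\rfloor .$$

Then $D=\Theta(\alpha k^2)$, $q=\Theta(\alpha^2k^2)$, $M=\Theta(\alpha^6k^6)$ and $r=\Theta(n/(\alpha^9k^{10}))$.

### The stream

A *gadget* has one row for each point of $\mathbb F_q^2$. It has one *line column* for each line with slope in $\{0,\dots,D-1\}$, and $D$ *private columns* for each row.

The *template* consists of $g$ disjoint gadgets, $m$ *junk rows* and $m$ *junk columns*. It has at most $4DT\le n/M$ vertices. Let $B$ be the set of all row–column pairs lying in a common gadget. Then $|B|\le2Dq^2T\le\varepsilon TM$.

The actual graph has clusters of $M$ vertices, with as many row clusters and column clusters as the template has rows and columns. A *cell* is a pair consisting of a row cluster and a column cluster. Split the complete bipartite graph of each cell into $M$ perfect matchings, called layers $1,\dots,M$.

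For $H\subseteq B$, define a random stream as follows. Choose a uniformly random bijection $\sigma$ from rows to row clusters and from columns to column clusters. Independently choose $A_c\in\{1,\dots,M\}$ uniformly for each cell $c$. Process the cells in a fixed order in each of two phases.

1. **Insertions.** Insert layers $1,\dots,A_c$ in each cell $c$.
2. **Deletions.** In a cell with a junk side, delete nothing. In a cell $c\in\sigma(B)$, delete layers $1,\dots,Y_c$, where
$$Y_c=\big(A_c-1[c\in\sigma(H)]\big)\bmod M\ \in\{0,\dots,M-1\}.$$
In every other cell, delete all inserted layers.

This is a valid stream of simple graphs. Each cell of $\sigma(H)$ retains exactly one layer. Every other cell without a junk side ends empty, unless it lies in $\sigma(B)$ and has $A_c=M$. Call these exceptions *spurious*. Their expected number is at most $|B|/M\le\varepsilon T$.

Fix a one-pass test with $s\ge1$ bits of memory. Let $a(H)$ be its acceptance probability on this stream. Because $\sigma$ is uniform, **$a(H)$ is invariant under permuting columns within a gadget.**

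**Lemma 7.** Let $e_1,\dots,e_\ell\in B\setminus H$ be vertex-disjoint, with $1\le\ell\le D$. Write $H_I=H\cup\{e_j:j\in I\}$. Then

$$\Big|\sum_{I\subseteq[\ell]}(-1)^{|I|}a(H_I)\Big|\le2\Big(\frac{2\sqrt s}{r}\Big)^\ell .$$

*Proof.* Give each $e_j$ its own $r$ junk rows and $r$ junk columns. Together with the endpoints of $e_j$, these form block $j$.

Condition on the set of clusters assigned to each block, and on $\sigma$ outside the blocks. Block $j$ now occupies a fixed square of $(r+1)^2$ cells. The cells $c_j=\sigma(e_j)$ are independent and uniform in their squares. Every other cell in these squares has a junk side.

Generate $A$ as $U+z$ modulo $M$, where $U$ is uniform and independent of everything else, and $z$ is a $0/1$ vector supported on the squares. For the stream of $H_I$, set $z_{c_j}=1[j\in I]$ and choose the other bits in the squares uniformly. For every $I$, the array $A$ is uniform and independent of $\sigma$, as required.

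On cells without a junk side,

$$A-1_{\sigma(H_I)}\equiv U-1_{\sigma(H)}\pmod M.$$

So the deletion phase depends only on $U$ and $\sigma$, and not on $I$ or $z$.

Fix $U$ and the algorithm's random string. The state after the insertion phase partitions the Boolean cube of vectors $z$ into at most $2^s$ sets. Their indicators $f_\omega$ do not depend on $c_1,\dots,c_\ell$. Given $\sigma$, the final answer is a function $\phi(\omega,\sigma)\in\{0,1\}$ of the state $\omega$. The alternating sum, under this conditioning, equals

$$2^\ell\sum_\omega\phi(\omega,\sigma)\,\widehat{f_\omega}(\{c_1,\dots,c_\ell\}).$$

The hypercontractive inequality states that $\sum_S\eta^{|S|}\hat f(S)^2\le\|f\|_{1+\eta}^2$ for $0<\eta\le1$; see [O'D14]. Apply it with $\eta=1/s$, after Cauchy–Schwarz:

$$\mathbb E_{c_1,\dots,c_\ell}\big|\widehat{f_\omega}(\{c_1,\dots,c_\ell\})\big|\le r^{-\ell}\Big(\sum_{|S|=\ell}\widehat{f_\omega}(S)^2\Big)^{1/2}\le\Big(\frac{\sqrt s}r\Big)^\ell\|f_\omega\|_{1+1/s}.$$

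Finally, (1) gives $\sum_\omega\|f_\omega\|_{1+1/s}\le2$. ∎

### The hard distributions

For each gadget row $v$, independently draw a parameter $\lambda$. Use $\lambda_Y$ in the YES case and $\lambda_N$ in the NO case. Then draw $y_v\in\{0,1\}^D$ with independent Bernoulli$(\lambda/D)$ coordinates.

Define $H$ as follows. For each $j\in[D]$, join $v$ to the $j$-th line through $v$ if $y_{v,j}=0$, and to its $j$-th private column if $y_{v,j}=1$.

In the YES case, each row has $y_v\ne0$ with probability at least $(1-\varepsilon/2)(1-1/e)>0.6$. With probability $1-o(1)$, at least $T/2$ rows have a private neighbor. The final graph then has a matching of size at least $TM/2$.

In the NO case, the final graph is covered by the clusters of the following template vertices:

- the line columns, of which there are $gDq\le\varepsilon T$;
- the junk vertices, of which there are at most $2\varepsilon T$;
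- the rows with $y_v\ne0$, and one side of each spurious cell.

The last group has expected size at most $1.5\varepsilon T$. So $\mu\le33\varepsilon TM<TM/(2\alpha)$ with probability at least $0.95$.

Thresholding an $\alpha$-approximation therefore gives a test with

$$\mathbb E_{\rm YES}\,a(H)-\mathbb E_{\rm NO}\,a(H)\ge1/4.\tag{5}$$

### Changing one row

Fix a row $v$ and all vectors $y_u$ with $u\ne v$. Write $a(H)$ as a multilinear polynomial in $y=y_v$:

$$a(H)=\sum_{S\subseteq[D]}b_S\prod_{j\in S}y_j .$$

Let $L_j$ be the $j$-th line column through $v$, and let $L_j'$ be the $j$-th private column of $v$. Let $R_j$ be the set of rows other than $v$ adjacent to $L_j$. Distinct lines through $v$ meet only at $v$, so the sets $R_j$ are disjoint.

For each $j$ with $y_j=1$, swap the columns $L_j$ and $L_j'$. This does not change $a$. In the resulting graph, $v$ is always adjacent to every $L_j$, and flipping $y_j$ toggles exactly the edges of

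$$E_j=R_j\times\{L_j,L_j'\}.$$

The sets $E_j$ are mutually vertex-disjoint and have at most $2q$ edges each.

The coefficient $b_S$ is the mixed difference of $a$ along the toggles $E_j$, for $j\in S$. Write each of these differences as a telescoping sum of single-edge differences. This expresses $b_S$ as a signed sum of at most $(2q)^{|S|}$ alternating sums of the kind in Lemma 7. Hence, for nonempty $S$,

$$|b_S|\le2\gamma^{|S|},\qquad\text{where }\gamma=4q\sqrt s/r .$$

Suppose $D\gamma\le1/2$. Given $\lambda$, the expectation of $a(H)$ is $\sum_Sb_S(\lambda/D)^{|S|}$. By Lemma 4, changing the parameter of $v$ from $\lambda_N$ to $\lambda_Y$ changes the acceptance probability by at most

$$\sum_{\ell>k}\binom D\ell\,2\gamma^\ell\le2^{1-k}.$$

Changing all $T$ rows therefore changes it by at most $T2^{1-k}\le1/8$, contradicting (5). Thus $D\gamma>1/2$, and

$$s>\Big(\frac r{8Dq}\Big)^2=\Omega\Big(\frac{n^2}{\alpha^{24}\log^{28}n}\Big).\qquad∎$$

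## 6. A sublinear-space algorithm: proof of Theorem 3

The algorithm runs greedy matching on a vertex sample, which implicitly removes vertices until the graph is sparse. Related sparsification by sampled greedy matching appears in [BHH19]. We then estimate a maximal matching of the remaining graph from a second, much smaller induced sample.

Assume $\varepsilon\le1$. Put $L=\log n$ and $\rho=L^{-1/16}$.

Run ordinary greedy matching until it has $\lceil\rho n\rceil$ edges, storing only the set of matched vertices. This takes $O(\rho n\log(1/\rho))$ bits. If the limit is never reached, output the greedy size. We may therefore assume $\mu\ge\rho n$, so additive errors of $o(\rho n)$ are negligible.

### The streaming procedure

In parallel, take independent vertex samples $S_1,S_2,S_3$ at rates $\rho$, $\rho^2$ and $1/L$. Initially no vertex is *marked* or *capped*.

An arriving edge is *live* if both endpoints are unmarked. Ignore all other edges. For a live edge:

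- each endpoint in $S_1$ marks the other endpoint;
- each endpoint in $S_2$ caps the other endpoint;
- if both endpoints are in $S_3$, store the edge.

Caps do not affect liveness. These rules define marks and caps on all vertices, but the algorithm records them only on $S_1\cup S_2\cup S_3$. It can do so because every mark or cap is caused by a sampled vertex.

Let $H$ and $K$ be the final sets of marked and capped vertices, and let $G^*=G-(H\cup K)$. Every edge of $G^*$ was live. So at the end the algorithm knows $G^*[S_3]$ and $(H\cup K)\cap S_3$.

Independently assign random distinct ranks to all vertex pairs. Let $M^*$ be the greedy maximal matching of $G^*$ in rank order, and put

$$Z=|H\cup K|+2|M^*|.$$

This is the size of a vertex cover of $G$, so always $Z\ge\mu$.

**Lemma 8.** We have $\mathbb EZ\le(2+o(1))\mu$. The expected number of live edges is at most $n/(2\rho)$.

*Proof.* First, whether an edge $e=uv$ is live depends only on $S'=S_1\setminus\{u,v\}$. To see this, compare the runs with samples $S_1$ and $S'$ before $e$ arrives. Only edges inside $S'\cup\{u,v\}$ can mark vertices of that set.

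Until $u$ or $v$ is marked, the two runs agree on this set. Edges inside $S'$ act identically. An edge from $u$ to $w\in S'$ does nothing if $w$ is marked, and otherwise marks $u$ in both runs. The same holds for $v$. So $e$ is live in both runs or in neither.

Let $x_e=\rho\Pr[e\text{ is live}]\le\rho$. It follows that $e$ marks each given endpoint with probability exactly $x_e$. A vertex is marked at most once, so

$$\sum_{e\ni v}x_e=\Pr[v\in H].$$

Thus $2\sum_ex_e=\mathbb E|H|\le n$, which bounds the expected number of live edges. Since $S_2$ is independent of the live edges, we also have $\mathbb E|K|\le\rho\,\mathbb E|H|$.

Let $y_e=\Pr[e\in M^*]$. A marked vertex is never matched by $M^*$, so $x+y$ has total weight at most 1 at each vertex. Its weight inside a vertex set of odd size $t\ge3$ is at most

$$\min\Big\{\frac t2,\ \frac{t-1}2+\rho\binom t2\Big\}=\frac{t-1}2\Big(1+\min\Big\{\frac1{t-1},\,\rho t\Big\}\Big)\le\frac{t-1}2(1+2\sqrt\rho).$$

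By Edmonds' theorem [Edm65], nonnegativity together with the vertex and odd-set constraints defines the matching polytope. So $(x+y)/(1+2\sqrt\rho)$ lies in that polytope. Therefore

$$\mathbb EZ\le2(1+\rho)\sum_e(x_e+y_e)\le(2+o(1))\mu.\qquad∎$$

The marks and caps take $O(\rho n)$ bits with probability $1-o(1)$. The stored edges take $O(n/(\rho L))=o(\rho n)$ bits in expectation. We abort if a budget of $O(\rho n)$ bits is exceeded, which happens with probability $o(1)$.

**Lemma 9.** From the stored data, one can estimate $Z$ within additive error $o(\rho n)$ with probability $1-o(1)$.

*Proof.* The sample $S_3$ estimates $|H\cup K|$ directly, with variance at most $nL$. It remains to estimate $|M^*|$.

*Step 1: degrees.* Given $S_1$, a vertex with $t$ live edges is uncapped with probability $(1-\rho^2)^t$. Hence

$$\mathbb E\sum_v\deg_{G^*}(v)^2\le n\rho^{-4}.$$

Also, with probability at least $1-1/n$, the maximum degree of $G^*$ is at most $\Delta=\lceil2\rho^{-2}\ln n\rceil$.

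*Step 2: local tests.* The standard recursive test for $e\in M^*$ examines the lower-ranked edges adjacent to $e$, in increasing order. It answers no as soon as one of them tests positive, and otherwise answers yes.

Yoshida, Yamamoto and Ito [YYI09] analyzed the same test for a random greedy independent set. On a graph with $n'$ vertices and $m'$ edges, the expected number of calls, summed over all starting vertices, is at most $n'+m'$. For the line graph of $G^*$, this bound is $\frac12\sum_v\deg_{G^*}(v)^2$.

Put $b=\lceil\rho^{-6}\rceil$. The expected number of edges whose test calls more than $b$ distinct edges is at most $\rho^2n$. By Markov's inequality, it suffices to estimate the number $Y$ of edges of $M^*$ whose test calls at most $b$ distinct edges.

From now on, fix $G^*$ and the ranks, and assume the degree bound $\Delta$. The sample $S_3$ is independent of these choices.

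*Step 3: certificates.* A *certificate* is a pair $(e,Q)$, where $Q$ is a connected set of at most $b$ edges of $G^*$ containing $e$. We require that the test for $e$, run in the graph $Q$, answers yes and calls every edge of $Q$.

For $f\in Q$, let $t(f)$ be the rank of the edge that made the test for $f$ answer no in this run. If the test answered yes, let $t(f)$ be the rank of $f$. An edge of $G^*$ outside $Q$ *interferes* if it is adjacent to some $f\in Q$ and has rank below $t(f)$. Let $J(e,Q)$ be the number of interfering edges.

If no edge interferes, induction on rank shows that the run in $G^*$ is identical to the run in $Q$. Conversely, if the runs are identical, every $f\in Q$ is called and examines all its adjacent edges of rank below $t(f)$, so no edge interferes. Hence

$$Y=\sum_{(e,Q)}1[J(e,Q)=0].$$

Put $N=2b\Delta$. Then $J(e,Q)\le N$. Building $Q$ outward from $e$ shows that there are at most $nN^b$ certificates.

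*Step 4: polynomial approximation.* Let $\delta=\rho^2N^{-b}$. By the small-error approximation of OR [BCWZ99] and symmetrization, there is a polynomial $P$ of degree $d=O(\sqrt{N\log(1/\delta)})$ with

$$|P(j)-1[j=0]|\le\delta\qquad(j=0,\dots,N).$$

For our parameters, $d=O(L^{15/16}\sqrt{\log L})\le N$. The sum

$$Y'=\sum_{(e,Q)}P(J(e,Q))$$

differs from $Y$ by at most $\rho^2n$.

Write $P(j)=\sum_{i\le d}c_i\binom ji$. The $c_i$ are the finite differences of $P$ at 0, so $|c_i|\le2^{i+1}$. Thus $Y'$ is the sum of $c_{|I|}$ over all triples $(e,Q,I)$, where $(e,Q)$ is a certificate and $I$ is a set of at most $d$ edges interfering with it.

Group the triples by the vertex set $W$ of $Q\cup I$. This gives $Y'=\sum_W a_W$, where each $W$ is connected and has at most $h=b+d+1$ vertices. The coefficient $a_W$ can be computed from $G^*[W]$ and the ranks.

*Step 5: the estimator.* The algorithm computes

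$$\widehat Y=\sum_{W\subseteq S_3}a_W\,L^{|W|},$$

which is an unbiased estimator of $Y'$.

Since $h\log L=o(L)$, we have $|a_W|\le h^{O(h)}=n^{o(1)}$ and $L^h=n^{o(1)}$. Each vertex lies in at most $(2h\Delta)^h=n^{o(1)}$ of the sets $W$. Terms for disjoint sets are independent, so $\operatorname{Var}\widehat Y\le n^{1+o(1)}$. Chebyshev's inequality completes the proof. ∎

To finish Theorem 3, note that Lemma 8 and Markov's inequality give

$$\Pr[Z\le(2+\varepsilon/2)\mu]\ge\varepsilon/6 .$$

Run $O(1/\varepsilon)$ independent copies and take the smallest estimate of $Z$. With probability at least $0.9$, it lies between $(1-o(1))\mu$ and $(2+\varepsilon/2+o(1))\mu$. Dividing it by $2+3\varepsilon/4$ gives a $(2+\varepsilon)$-approximation. The total space is $O(\rho n\log(1/\rho))=O(n/L^{1/17})$. ∎

## 7. Remaining questions

Two gaps remain. For constant $\alpha>2$ in insertion-only streams, our upper and lower bounds have different powers of $\log n$. In dynamic streams, Theorem 2 gives the optimal exponent of $n$ for all $\alpha=n^{o(1)}$, but it does not match the $\tilde O(n^2/\alpha^4)$ upper bound for polynomial $\alpha$.
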